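\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\CO}{\mathscr{O}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\SH}{\mathscr{H}}
\newcommand{\SB}{\mathscr{B}}
\newcommand{\SN}{\mathscr{N}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\opp}{\mathrm{opp}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\Hilb}{\mathrm{Hilb}}
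\newcommand{\St}{\mathrm{St}}
\newcommand{\iso}{\xrightarrow{\sim}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Mod}{Mod}

\begin{document}

\title{Procesi bundles and microlocalization for quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, on every Nakajima quiver variety and in every characteristic, a tilting bundle having the structure sheaf as a direct summand. It is obtained by iterating quantization and Frobenius descent. Over $\C$, its quantization gives an analogue $H_\lambda$ of the rational Cherednik algebra for an arbitrary quiver. For every parameter $\lambda$, we identify $H_\lambda$-modules with microlocal modules on a suitable resolution.
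\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Procesi bundle on $\Hilb^n\C^2$ has two basic properties \cite{Ha}. It is a tilting bundle, that is, it has no higher self-extensions and it generates the derived category. And the structure sheaf is one of its direct summands. After quantization, the first property produces an algebra of finite global dimension, the rational Cherednik algebra $H_c$. The second produces the idempotent $e$ for which $eH_ce$ is the algebra of global sections of the quantized structure sheaf. Kashiwara and Rouquier \cite{KR} obtained this sheaf by Hamiltonian reduction and proved a localization theorem for it. They reach the quantized Procesi bundle only afterwards, through a Morita equivalence, and they ask for a direct construction.

Hamiltonian reduction applies to any Nakajima quiver variety, but it yields only the analogue $A_\lambda$ of $eH_ce$. Here we supply the missing bundle and the missing algebra.
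\begin{itemize}
\item Over $\C$, and over any algebraically closed field of positive characteristic, every quiver variety with generic stability parameter carries a tilting bundle having the structure sheaf as a direct summand (Corollary~\ref{cor:main}). There is no restriction on the quiver, the dimension vector, the framing or the characteristic.
\item After reflections, which do not change the variety, this bundle comes from a Cohen--Macaulay module $P_\delta$ on the zero fibre of the moment map. Here $\delta$ is a generic real slope. The same module gives a tilting bundle on the quiver variety $X_\theta$ for every generic $\theta$ (Theorem~\ref{th:tilt}).
\item Over $\C$, the module $P_\delta$ quantizes to an equivariant module over the Weyl algebra. Its endomorphism algebra $H_\lambda$ has finite global dimension, and $eH_\lambda e=A_\lambda$ for suitable $\delta$. When $\lambda-\delta$ is dominant with respect to $\theta$, the category of $H_\lambda$-modules is equivalent to that of microlocal modules on $X_\theta$. Every $\lambda$ satisfies this condition for some $\theta$ (Theorem~\ref{th:loc}).
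\end{itemize}
The dictionary with \cite{KR} is as follows.
$$\boxed{\begin{array}{l|l}
\Hilb^n\C^2 & X_\theta\\[.5ex]
\text{Procesi bundle} & P_\delta\\[.5ex]
\C[\C^{2n}]\rtimes S_n & \End(P_\delta)\\[.5ex]
eH_ce\subset H_c & A_\lambda\subset H_\lambda
\end{array}}$$

\medskip
Here is the closest earlier work. Bezrukavnikov and Kaledin \cite{BK} introduced the method of splitting a quantization in large characteristic and lifting the resulting bundle to characteristic zero. Kaledin \cite{Ka} used it to construct a tilting bundle on every conical symplectic resolution over $\C$. It was applied to Hamiltonian reductions in \cite{BFG,BL}. The method says nothing about small primes, and it does not show that the bundle has a summand of rank one.

Losev \cite[\S\,1.5]{Lo} isolated the existence of such a summand as the hypothesis $(\heartsuit)$ under which he proves a localization theorem. It was known for resolutions of quotient singularities \cite{BK}, for parabolic Slodowy varieties \cite{BM} and for smooth Coulomb branches \cite{We}. These families contain the quiver varieties of finite and affine type $A$, but only special ones of other types. Our first result proves $(\heartsuit)$ for all quiver varieties. Quantized Procesi bundles for wreath products were studied in \cite{GL}, and localization for $A_\lambda$ in \cite{BPW,MN1,MN2}. The weight conditions that we use are the windows of \cite{SV,HLS}, which go back to \cite{Te}. In characteristic zero, Proposition~\ref{prop:window} is a form of the results of \cite{HLS}.

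\medskip
The idea of the construction is to work on the affine scheme $\mu^{-1}(0)$ and not on its quotient. There, equivariant modules without higher self-extensions are plentiful. In characteristic $p$, such a module $M$ can be quantized. Near the origin, the quantization is the tensor product of a splitting module with a new module $\Phi(M)$ of the same kind. So $\Phi$ can be iterated. It preserves the property of generating the derived category of $X_\theta$, in the form that we need, and it contracts weights by a factor $p$ towards a fixed polytope. After finitely many steps the weights fit in a window, where extensions on $\mu^{-1}(0)$ and on $X_\theta$ agree. The Steinberg module shows that the structure sheaf can be added at each step.

We do not prove $(\heartsuit)$ for arbitrary symplectic resolutions. Over $\C$, the construction uses an auxiliary prime, and we do not show that the result is independent of it.

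\medskip
The paper is arranged as follows. In \S\,\ref{sec:classical} we study equivariant modules on $\mu^{-1}(0)$, and in \S\,\ref{sec:window} we compare their extensions with those on $X_\theta$. In \S\,\ref{sec:frob} we quantize these modules and construct $\Phi$. The main results are in \S\,\ref{sec:main}: tilting bundles in \S\,\ref{sec:tilt} and microlocalization in \S\,\ref{sec:loc}. The Hilbert scheme is discussed in \S\,\ref{sec:hilb}.

\section{Modules on the zero fibre of the moment map}\label{sec:classical}

\subsection{Notations}

\subsubsection{}
The field $k$ is either $\C$ or an algebraically closed field of characteristic $p>0$. We fix a finite quiver with vertex set $I$ (loops are allowed) and $v,w\in\Z_{\ge0}^I$. Vertices with $v_i=0$ are deleted. As in \cite{CB}, we add a vertex $\infty$ and $w_i$ arrows $\infty\to i$, and we put $\alpha=(v,1)$. Let $(\ ,\ )$ be the symmetrized Euler form of the enlarged quiver, and let $\epsilon_i$ be the coordinate vectors.

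Let $V$ be the space of representations of dimension $\alpha$. Let $G=\prod_{i\in I}\GL_{v_i}$, with Lie algebra $\g$ and diagonal torus $T$. We identify $\Z^I$ with the group of characters of $G$ by means of determinants. Let $\bV=T^*V$ and let $\mu\colon\bV\to\g^*$ be the moment map. We put
$$S=k[\bV],\qquad O=S/(\mu),\qquad R=O^G.$$
These rings are graded by degree, and $\m\subset O$ is the ideal of the origin.

By a \emph{module} without further qualification, we mean a finitely generated graded $G$-equivariant $O$-module. The groups $\Hom$ and $\Ext$ are taken in the category of all $G$-equivariant $O$-modules, gradings being forgotten. Thus $\Ext^i(O\otimes U,N)=\Ext^i_G(U,N)$ for a representation $U$. We write $M\chi$ for the twist of $M$ by a character $\chi$, and $\add M$ for the category of direct summands of finite sums of copies of $M$.

\subsubsection{}
An element $\theta\in\Z^I$ is \emph{generic} if $\theta\cdot\gamma\ne0$ for all $0<\gamma\le v$. Put $\theta_\infty=-\theta\cdot v$. A point of $\bV$ is semistable if $\theta\cdot\dim N\ge0$ for all its subrepresentations $N$. For generic $\theta$, the semistable locus $\bV^\sst$ is a principal $G$-bundle over its quotient \cite{Ki}. The quiver variety
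$$X=X_\theta=\mu^{-1}(0)^\sst/G$$
is smooth and symplectic, and it is projective over $\Spec R$. We put $d=\dim\bV-2\dim G$, its dimension. A module $M$ descends to a coherent sheaf $M_X$, and $L=(O\theta)_X$ is ample.

\subsubsection{}
For a cocharacter $\beta$ of $T$, let $u(\beta)$ and $b(\beta)$ be the sums of the positive weights of $\beta$ on $V$ and on $\g$. Put $a(\beta)=u(\beta)+u(-\beta)$. For a module $M$, we put
$$h_M(\beta)=\text{the largest weight of $\beta$ on }\Tor^S_*(M,k).$$
This function is subadditive in $\beta$. We call $\beta$ \emph{elementary} if $\beta\neq0$ and its coordinates lie all in $\{0,1\}$ or all in $\{0,-1\}$. Its pairing with $\delta\in\R^I$ is then $\delta(\beta)=\pm\delta\cdot\gamma$ for some $0<\gamma\le v$.

\begin{definition}
An element $\delta\in\R^I$ is \emph{regular} if $\delta\cdot\gamma\notin\Z$ for all $0<\gamma\le v$. A module $M$ \emph{lies in the window of $\delta$} if $h_M(\beta)<u(\beta)+\delta(\beta)$ for all elementary $\beta$.
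\end{definition}

\subsection{Reduction to the dominant case}
We say that $(v,w)$ is \emph{dominant} if the enlarged quiver is connected and $(\alpha,\epsilon_i)\le0$ for all $i\in I$. The next two lemmas are essentially known \cite{Ma,CB}. We give proofs valid in any characteristic.

\begin{lemma}\label{lem:refl}
A non-empty quiver variety with generic $\theta$ is isomorphic to one with $(v,w)$ dominant.
\end{lemma}

\begin{proof}
Replace $\theta$ by a nearby real vector whose coordinates are linearly independent over $\Q$. A stable representation is indecomposable, so the enlarged quiver is connected. Suppose $(\alpha,\epsilon_i)>0$. There is then no loop at $i$. The arrows at $i$ give maps $f\colon V_i\to V^\sharp$ and $g\colon V^\sharp\to V_i$, where $V^\sharp$ is a sum of spaces at neighbouring vertices. The equation at $i$ is $gf=0$, and the other equations involve $f$ and $g$ only through $fg$.

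If $\theta_i<0$, then $f$ is injective at semistable points. Replace $V_i$ by $V^\sharp/f(V_i)$, let $g'$ be the projection, and define $f'$ by $f'g'=fg$. This is an equivalence, in families, between representations with $f$ injective and representations with $g'$ surjective. On the first side, semistability can be tested on subrepresentations with $N_i=f^{-1}(N^\sharp)$. On the second side, semistability for $s_i\theta$ can be tested on those with $N'_i=g'(N^\sharp)$. These correspond bijectively, with $\dim N'=s_i\dim N$. Hence $X_\theta(\alpha)\simeq X_{s_i\theta}(s_i\alpha)$. If $\theta_i>0$, use the inverse construction. Since $s_i\alpha<\alpha$, the process stops.
\end{proof}

\emph{From now on, $(v,w)$ is dominant, except in Corollary~\ref{cor:main}.}

\begin{lemma}\label{lem:flat}
\begin{enumerate}[\rm(i)]
\item We have $a(\beta)>2b(\beta)$ for every elementary $\beta$.
\item The components of $\mu$ form a regular sequence. In particular, $S$ is free over $k[\g^*]$ and $h_O=b$.
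\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $0<\gamma<\alpha$ and write $\gamma_i=t_i\alpha_i$. We have Kac's identity
$$-(\gamma,\alpha-\gamma)=\sum_{i\to j}\alpha_i\alpha_j(t_i-t_j)^2-\sum_i(\alpha,\epsilon_i)\alpha_it_i(1-t_i).$$
As $t_\infty\in\{0,1\}$, all terms contribute non-negatively and $t$ is not constant. Hence $-(\gamma,\alpha-\gamma)\ge1$. If the two eigenspaces of $\beta$ have dimensions $\gamma$ and $\alpha-\gamma$, this number is $a(\beta)-2b(\beta)$.

(ii) Let $\alpha=\gamma^1+\dots+\gamma^m$ with all $\gamma^r>0$. Then
\begin{equation}\label{eq:tree}
-\sum_{r<s}(\gamma^r,\gamma^s)\ge m-1.
\end{equation}
Indeed, if $m>1$, then $(\gamma^1,\gamma^s)\le-1$ for some $s>1$. We merge these two vectors and use induction.

The fibre of $\mu^{-1}(0)$ over $x\in V$ has dimension $\dim V-\dim G+\dim\g_x$. So it suffices to show that $\{(x,\xi)\in V\times\g\,;\,\xi x=0\}$ has dimension at most $\dim V$. Let $\xi$ act by $0$ at $\infty$, and let $\gamma^1,\dots,\gamma^m$ be the non-zero dimension vectors of the spaces $\ker(\xi-c)^r/\ker(\xi-c)^{r-1}$. The space of $\xi$-linear maps $V_i\to V_j$ has dimension $\sum_r\gamma_i^r\gamma_j^r$, and $\xi$ has at most $m-1$ non-zero eigenvalues. The pairs $(x,\xi)$ with $\xi$ of a given Jordan type therefore form a set of dimension at most $\dim V+m-1+\sum_{r<s}(\gamma^r,\gamma^s)$. Now apply \eqref{eq:tree}.
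\end{proof}

We say that $M$ is \emph{Cohen--Macaulay} if $\Tor^S_i(M,k)=0$ for $i>\dim G$. It is then maximal Cohen--Macaulay over $O$, and $M_X$ is locally free.

\subsection{Good filtrations}\label{sec:good}
A representation of $G$ is \emph{good} if it has a filtration by dual Weyl modules. It is \emph{tilting} if it is finite dimensional and both it and its dual are good. Over $\C$, every representation is good. We use the following facts (see \cite[II.3, II.4, II.10, II.E]{Ja} for (a), (b) and (d)).
\begin{enumerate}[(a)]
\item $N$ is good if and only if $\Ext^1_G(\Delta,N)=0$ for all Weyl modules $\Delta$, and then $\Ext^{>0}_G(\Delta,N)=0$. In particular, a representation with a finite left resolution by good ones is good. Tensor products of good representations are good.
\item A Weyl module embeds in a tilting module, with quotient filtered by Weyl modules of smaller highest weights. Hence $N$ is good if $\Ext_G^{>0}(U,N)=0$ for all tilting $U$. A finite dimensional good representation is a quotient of a tilting module.
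\item The rings $k[V]$, $S$ and $k[\g^*]$ are good \cite{Do}.
\item In characteristic $p$, the Steinberg module $\St$ is tilting, and it is simple and projective over the Frobenius kernel $G_1$. The functor $U\mapsto\St\otimes U^{(1)}$ preserves Weyl modules and dual Weyl modules.
\item Let $B$ be a finitely generated commutative $G$-algebra and $N$ a finitely generated equivariant $B$-module. Each $H^i(G,N)$ is finite over the finitely generated algebra $B^G$ \cite{TvdK}. If $G_{\rm u}$ is a maximal unipotent subgroup, then $N^{G_{\rm u}}$ is finite over $B^{G_{\rm u}}$ \cite{Gr}.
\end{enumerate}
Resolutions of the following kind are used in \cite{RSV}.

\begin{lemma}\label{lem:res}
The ring $O$ is good. A good module $M$ has a resolution by modules $O\otimes U_i$, with $U_i$ graded and tilting, all of whose syzygies are good.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:flat}, the bar complex with terms $S\otimes(k[\g^*]_{>0})^{\otimes i}$ resolves $O$. Its terms are good and it is finite in each degree. So $O$ is good.

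Choose homogeneous weight vectors generating $M^{G_{\rm u}}$ over $O^{G_{\rm u}}$. They define maps from Weyl modules to $M$, which extend to tilting modules by (a) and (b). Adding further tilting modules, we get a surjection $O\otimes U_0\to M$ which is surjective on $G_{\rm u}$-invariants, hence on $\Hom_G(\Delta,-)$. Its kernel is good by (a), and we continue.
\end{proof}

\subsection{Completions}
Let $\hat R$ be the completion of $R$ at $R_{>0}$, and write $\hat N=\hat R\otimes_RN$. The groups $\Ext^i$ between finitely generated equivariant $O$-modules commute with this flat base change. By geometric reductivity, every non-empty closed $G$-stable subset of $\Spec\hat O$ contains the origin. We call an equivariant $\hat O$-module \emph{algebraic} if it is a direct summand of $\hat N$, for a finitely generated equivariant $O$-module $N$ which need not be graded.

\begin{lemma}\label{lem:formal}
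For algebraic $M$ and $N$, we have
$$\Hom(M,N)\iso\varprojlim_j\Hom(M/\m^jM,N/\m^jN).$$
\end{lemma}

\begin{proof}
Using presentations, we reduce to showing that $\hat R\otimes_R N^G\iso\varprojlim(N/\m^jN)^G$ for a finitely generated equivariant $O$-module $N$. By \S\,\ref{sec:good}\,(e), $\bigoplus_jH^i(G,\m^jN)$ is finite over the noetherian ring $\bigoplus_jR_{\ge j}$. For $i=0$, this shows that the $(\m^jN)^G$ define the adic topology of $N^G$.

Let $K_j\subset H^1(G,\m^jN)$ be the cokernel of $N^G\to(N/\m^jN)^G$. The submodule $\bigoplus K_j$ is generated in degrees $i\le j_0$ for some $j_0$, so every $K_j$ is killed by $R_{\ge j_0}$. Let $j\ge j_0$. For $r\gg0$ we have $R_{\ge j+r-i}\subset R_{\ge j_0}R_{\ge j-i}$ for all $i\le j_0$. Hence $K_{j+r}\to K_j$ is zero, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:grad}
If $N$ is algebraic and $\Ext^1(N,N)=0$, then $N\simeq\hat M$ for a graded module $M$.
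\end{lemma}

\begin{proof}
Put $N_j=N/\m^jN$. Let $\Gamma_j$ be the group scheme of pairs $(t,\phi)$, where $t\in\Gm$ and $\phi$ is a $G$-linear automorphism of $N_j$ with $\phi(fn)=t^{\deg f}f\phi(n)$ for homogeneous $f\in O$. Twisting $N\otimes k[\varepsilon]/(\varepsilon^r)$ by the action of $1+\varepsilon\in\Gm$ gives a flat deformation of $N$. It is trivial, since $\Ext^1(N,N)=0$. So $\Gamma_j$ has a point over $1+\varepsilon$ for every $r$. Therefore $\Gamma_j\to\Gm$ does not factor through a finite subscheme, and it is surjective.

Let $\Gamma'_j$ be the image of $\Gamma_l(k)$ in $\Gamma_j(k)$ for $l\gg0$. These algebraic groups map onto $\Gm$, and $\Gamma'_{j+1}\to\Gamma'_j$ is surjective. Choose tori $\Theta_j\subset\Gamma_j'$ such that $\Theta_1\to\Gm$ and all $\Theta_{j+1}\to\Theta_j$ are surjective. The character group of $\Theta_j$ is generated by $t$ and the weights of $N_1$, so $\Theta_j\iso\Theta_1$. Thus the $N_j$ are compatibly graded by characters of $\Theta_1$. Choosing representatives modulo $\Z t$ gives compatible $\Z$-gradings. Let $M$ be the degreewise limit of the $N_j$. Lemma~\ref{lem:formal} gives $\hat M\simeq N$.
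\end{proof}

The completion of an indecomposable graded module has a local endomorphism ring. By the Krull--Schmidt argument, two modules with isomorphic completions have the same indecomposable summands up to shifts of the grading. We shall not distinguish between such modules.

\subsection{Restriction to the semistable locus}\label{sec:window}

\subsubsection{}\label{sec:HN}
We recall the Harder--Narasimhan stratification of $\bV$ for the slope $-\theta\cdot\gamma/\sum_i\gamma_i$ (cf.\ \cite{Re}). Represent an unstable type by a flag $0\subset F_1\subset\dots\subset F_m$ of coordinate subspaces. For $r<m$, let $\beta_r$ be the elementary cocharacter whose weight on $F_r$ exceeds by one its weight on the remaining coordinates. Put $\beta=\sum_r\beta_r$. Then
\begin{equation}\label{eq:betar}
\theta(\beta_r)=\theta\cdot\dim F_r<0,\qquad a(\beta)=\sum_ra(\beta_r).
\end{equation}
In this subsection, weights are weights of $\beta$. Let $\bV_+$ and $\g_+$ be the sums of the non-negative weight spaces. Let $G_+$ be the stabilizer of the flag and $\bV_0$ the zero weight space. Let $\bV_0^\circ\subset\bV_0$ be the open subset where all blocks are semistable, and let $\bV_+^\circ\subset\bV_+$ be its inverse image. We have
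\begin{equation}\label{eq:stab}
x\in\bV_+^\circ,\quad\xi\in\g,\quad\xi x\in\bV_+\quad\Longrightarrow\quad\xi\in\g_+.
\end{equation}
Otherwise, the component of $\xi$ of lowest weight would give a non-zero morphism from a semistable block to one of smaller slope.

The map $G\times_{G_+}\bV_+\to\bV$ is proper, and it sends the complement of $\Sigma=G\times_{G_+}\bV_+^\circ$ to points with a strictly larger polygon. On $\Sigma$ it is injective, and it is unramified by \eqref{eq:stab}. So we can pass from $\bV$ to $\bV^\sst$ by removing the strata one at a time, each $\Sigma$ being a smooth closed subvariety of what remains.

For $z\in\bV_0^\circ$, a subscript $z$ denotes localization at the functions of weight zero which do not vanish at $z$. The ring $S_z$ has a unique maximal homogeneous ideal for the weight grading. Its residue field is denoted by $k(z)$.

\begin{lemma}\label{lem:A}
Let $\SH$ be a bounded below complex of equivariant $S$-modules. Assume that, for every stratum and every $z\in\bV_0^\circ$, the cohomology of $\SH\otimes_S^Lk[\bV_+]_z$ has weights $<a(\beta)-b(\beta)$. Then the equivariant cohomology of $\SH$ is the same on $\bV$ and on $\bV^\sst$.
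\end{lemma}

\begin{proof}
Let $\SN$ be the normal bundle of $\Sigma$. The local cohomology sheaf of $\CO_\bV$ along $\Sigma$ has an exhaustive filtration with quotients $(\Sym^r\SN^*)^*\otimes\det\SN$. So it suffices to show that
$$R\Gamma\bigl(\bV_+^\circ,\ \SH\otimes^L(\Sym^r\SN^*)^*\otimes\det\SN\bigr)$$
has no $G_+$-cohomology. The fibre of $\SN$ at $z$ is the cokernel of the injection $\g/\g_+\to\bV/\bV_+$. Its weights are negative, with sum $b(\beta)-a(\beta)$. Hence the cohomology of the complex above has negative weights. Functions on the unipotent radical of $G_+$ have weights $\le0$, so the cohomology of this radical still has negative weights. As $\beta$ is central in the Levi quotient, the $G_+$-cohomology vanishes.
\end{proof}

\begin{lemma}\label{lem:B}
Let $M$ and $N$ be finitely generated $O$-modules, with $\Q$-gradings compatible with the weights on $O$. Let $z\in\bV_0^\circ$. Assume that $\Tor^S_*(M,k(z))$ has weights $\ge m_0$ and that $\Tor^S_*(N,k(z))$ has weights $\le n_0$. Then the cohomology of $\RHom_O(M,N)\otimes_S^Lk[\bV_+]_z$ has weights $\le n_0-m_0-b(\beta)$.
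\end{lemma}

\begin{proof}
We work over $S_z$. Let $F$ be a minimal graded free resolution of $M$. Its generators have weights $\ge m_0$. Put $\varphi(x,\xi)=\langle\mu(x),\xi\rangle\in S\otimes k[\g]$. We use the construction of Shamash and Eisenbud \cite[Theorems 7.1 and 7.2]{Ei}, giving $\g^*$ cohomological degree $2$. It provides $\sigma\in\End_S(F)\otimes k[\g]$, of degree $1$ and weight $0$, with $\sigma^2=\varphi$, such that $\RHom_O(M,N)$ is the complex $\Hom_S(F,N)\otimes k[\g]$ with differential induced by $\sigma$. Let $K$ be the Koszul resolution of $k[\bV_+]$. We must estimate the cohomology of
$$C=\Hom_S(F,N\otimes_SK)\otimes k[\g].$$

Differentiating $\sigma^2=\varphi$ along $y\in\bV$, in a basis of $F$, shows that $\partial_y\varphi$ is homotopic to zero on $C$. So are the equations of $\bV_+$. The functions $\partial_y\varphi$ cut out the set where $\xi x=0$. By \eqref{eq:stab}, weight coordinates $\eta_1,\dots,\eta_c$ on $\g/\g_+$ act nilpotently on $H^*(C)$. Hence each $C[\eta_i^{-1}]$ is acyclic. The \v Cech complex now shows that $C$ has the same cohomology, up to a shift, as
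$$\Hom_S(F,N\otimes_SK)\otimes J,\qquad J=H^c_{\g_+}(\g,\CO_\g).$$
The space $J$ is spanned by the elements $f\prod_i\eta_i^{-n_i}$ with $f\in k[\g_+]$ and $n_i\ge1$. Its weights are $\le-b(\beta)$. Filter $N\otimes_S K$ by its truncations. Its cohomology $\Tor_*^S(N,k[\bV_+])$ has weights $\le n_0$, as one sees from a minimal resolution of $N$. The estimate follows.
\end{proof}

\begin{prop}\label{prop:window}
Let $M$ and $N$ be modules such that
$$h_M(-\beta)+h_N(\beta)<a(\beta)\quad\text{for all elementary $\beta$ with $\theta(\beta)<0$.}$$
Then $\Ext^i(M,N)\iso\Ext^i_X(M_X,N_X)$ for all $i$. This holds in particular when $M$ and $N$ lie in the same window.
\end{prop}

\begin{proof}
By \eqref{eq:betar} and subadditivity, the inequality holds for the cocharacter of each stratum. The weights of $\Tor^S_*(M,k(z))$ are among those of $\Tor^S_*(M,k)$, and likewise for $N$. Apply Lemmas \ref{lem:B} and \ref{lem:A} to $\RHom_O(M,N)$.
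\end{proof}

By Lemma~\ref{lem:flat}, this applies to $M=N=O$. Together with Lemma~\ref{lem:res}, it gives
\begin{equation}\label{eq:RO}
R\Gamma(X,\CO_X)=R.
\end{equation}
In particular, $X$ is non-empty and connected.

\section{Quantization and Frobenius descent}\label{sec:frob}

\subsection{Admissible modules}

\begin{definition}
A module $M$ is \emph{admissible} if it is Cohen--Macaulay and $M\oplus(O\otimes U)$ has no higher self-extensions, for every tilting $U$.
\end{definition}

The modules $O\otimes U$ with $U$ tilting are admissible. An admissible module is good, by \S\,\ref{sec:good}\,(b).

We need a way of saying that $M_X$ generates $N_X$ which survives deformation. An \emph{$M$-resolution} of $N$ is a complex
$$\cdots\to C_1\to C_0\to C_{-1}=N\to0$$
which becomes exact under $\Hom(M,-)$, and in which $C_0,C_1,\ldots$ are finite sums of graded shifts of $M$. It exists because the $\Hom$ groups are finite over $R$, and it is unique up to homotopy. We write $N\prec M$ if its restriction to $\bV^\sst$ is exact in degrees $\le d$. Since $\Ext_X^{d+1}$ vanishes on coherent sheaves, we have:
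\begin{equation}\label{eq:thick}
\text{if $N\prec M$, then $N_X$ is in the thick subcategory generated by $M_X$.}
\end{equation}

\begin{lemma}\label{lem:start}
There is an integer $n$ such that $O\prec O\theta^{-1}\oplus\dots\oplus O\theta^{-n}$.
\end{lemma}

\begin{proof}
For a module $K$, the space $\bigoplus_{i\ge1}(K\theta^i)^G$ is finite over $\bigoplus_{i\ge0}(O\theta^i)^G$. So there is a map $C\to K$, with $C$ a finite sum of modules $O\theta^{-i}$ ($i\ge1$), which is surjective on $\Hom(O\theta^{-i},-)$ for all $i\ge1$. It is surjective over $\bV^\sst$, because $G$ acts freely there. Apply this to $O$ and to the successive kernels, $d+2$ times. Take $n$ larger than all the exponents used, and continue the complex to a resolution.
\end{proof}

\subsection{Two deformations}

\subsubsection{}
We treat the following two cases together.

\smallskip
\noindent(D) Let $D$ be the Weyl algebra of $V$, and let $\tau\colon\g\to D$ be given by the action on $k[V]$. Fix $\lambda\in k^I$. A \emph{Harish-Chandra module} is a $G$-equivariant $D$-module on which the differential of the $G$-action is $\tau+\lambda$. Let $D_\hbar$ be the graded Weyl algebra, with $[\partial,x]=\hbar$ and $\deg\hbar=2$. Harish-Chandra modules over $D_\hbar$ are defined by the same condition multiplied by $\hbar$. We put $\varpi=\hbar$. The \emph{general fibre} of such a module $\tilde M$ is $\tilde M/(\hbar-1)\tilde M$.

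\smallskip
\noindent(W) Let $k=\overline{\F}_p$. Let $\W$ be its ring of Witt vectors, and fix an embedding $\W\subset\C$. We consider $G_\W$-equivariant modules over $O_\W$, which is flat over $\W$ by Lemma~\ref{lem:flat}. We put $\varpi=p$. The \emph{general fibre} of $\tilde M$ is $\C\otimes_\W\tilde M$.

\smallskip
In both cases, a \emph{lift} of a module $M$ is a finitely generated graded object $\tilde M$ without $\varpi$-torsion such that $\tilde M/\varpi\tilde M=M$. Nakayama's lemma holds for $\varpi$. In case (D), the general fibre has a good filtration with associated graded $M$.

In case (D), let $\tilde Q$ be the left adjoint of the forgetful functor to representations of $G$. Then $\tilde Q(U)$ is the zeroth homology of the Chevalley--Eilenberg complex $D_\hbar\otimes\bigwedge\g\otimes U$, which reduces to the Koszul complex of $\mu$. So $\tilde Q$ is exact and $\tilde Q(U)$ is a lift of $O\otimes U$. Its general fibre $Q(U)$ satisfies
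\begin{equation}\label{eq:adj}
\Ext^i(Q(U),N)=\Ext^i_G(U,N)
\end{equation}
in the category of Harish-Chandra modules. In case (W), a tilting module $U$ lifts to $\W$ \cite[II.E]{Ja}, and we put $\tilde Q(U)=O_\W\otimes U_\W$.

Let $U$ be tilting and let $\tilde N$ be a lift of a good module $N$. In both cases, $\Ext_G^{>0}(U,\tilde N)=0$ by Nakayama's lemma. Hence $\Hom(\tilde Q(U),\tilde N)$ commutes with reduction modulo $\varpi$ and with passage to the general fibre.

\begin{prop}\label{prop:lift}
\begin{enumerate}[\rm(i)]
\item An admissible module $M$ has a lift $\tilde M$, unique up to isomorphism. It has a resolution by objects $\tilde Q(U_i)$ with $U_i$ tilting.
\item Let $M\oplus N$ be admissible. Then $\Hom(\tilde M,\tilde N)$ commutes with reduction modulo $\varpi$ and with passage to the general fibre. The general fibres have no higher extensions.
\item Assume in addition that $k$ has characteristic $p$ and that $N\prec M$. Then an $M$-resolution $C$ of $N$ lifts to a complex $\tilde C$ such that $\Hom(\tilde M,\tilde C)$ is exact and $H_i(\tilde C)$ is supported on the unstable locus for $i\le d$.
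\end{enumerate}
\end{prop}

In case (D), the support in (iii) is taken over the central subalgebra generated by $\hbar$ and the $x^p,\partial^p$. Its spectrum is the product of a line and the Frobenius twist of $\bV$.

\begin{proof}
Let $F=O\otimes U_\bullet$ be a resolution of $M$ as in Lemma~\ref{lem:res}. Its syzygies are good, so $\Hom^\bullet(F,F)$ computes $\Ext^*(M,M)$. Lift the differential to a map $\partial$ on $\tilde Q(U_\bullet)$. If $\partial^2\equiv0$ modulo $\varpi^r$, then $\varpi^{-r}\partial^2$ gives a class in $\Ext^2(M,M)=0$. So we can change $\partial$ by a multiple of $\varpi^r$ and get $\partial^2\equiv0$ modulo $\varpi^{r+1}$. The corrections converge, for reasons of degree in case (D) and by completeness in case (W). The resulting complex resolves a lift $\tilde M$.

The complex $\Hom(\tilde Q(U_\bullet),\tilde N)$ has no $\varpi$-torsion. Its reduction computes $\Ext^*(M,N)$, and its general fibre computes the extensions between the general fibres. This gives (ii). It also gives uniqueness, by lifting the identity of $M$.

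For (iii), assume that $C$ has been lifted up to degree $i$, and that the kernel $K_i$ of $\Hom(\tilde M,\tilde C_i)\to\Hom(\tilde M,\tilde C_{i-1})$ reduces to the corresponding kernel for $C$. Lift the components of $C_{i+1}\to C_i$ to $K_i$. Then $\Hom(\tilde M,\tilde C_{i+1})\to K_i$ is surjective by Nakayama's lemma, so $K_{i+1}$ has the same property. This constructs $\tilde C$.

We have $H_i(\tilde C)/\varpi H_i(\tilde C)\subset H_i(C)$. So for $i\le d$, the semistable part of the support of $H_i(\tilde C)$ does not meet $\varpi=0$. Its image in the geometric quotient is closed and $\Gm$-stable. That quotient is projective over the spectrum of the graded ring of invariants (\cite{Se} in case (W)). A non-empty closed $\Gm$-stable subset of it meets the fibre over the maximal homogeneous ideal, which contains $\varpi$. Hence the semistable part of the support is empty.
\end{proof}

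We denote the general fibre by $M_\lambda$ in case (D) and by $M_\C$ in case (W).

\subsection{The splitting module}\label{sec:split}
Until the end of \S\,\ref{sec:frob}, $k$ has characteristic $p$ and we are in case (D) with $\lambda=0$. We write $M_D$ for the general fibre.

\subsubsection{}
A prime denotes the Frobenius twist. Thus $G'=G/G_1$, and the centre of $D$ is $S'=k[\bV']$. Everything is defined over $\F_p$, so $(O',G')$ is a copy of $(O,G)$. The algebra $D$ is Azumaya over $S'$, and the elements $\tau(\xi)^p-\tau(\xi^{[p]})$ are the components of $\mu'$ \cite{BMR}. Hence Harish-Chandra modules are modules over $\bar D=D\otimes_{S'}O'$, and $Q(U)=\bar D\otimes_{\mathfrak u}U$, where $\mathfrak u$ is the restricted enveloping algebra of $\g$. In particular, $Q(U)$ is projective over $\bar D$ when $U$ is projective over $G_1$.

The group $G_1$ acts trivially on the $D$-linear maps between two Harish-Chandra modules. The fibre of $\bar D$ at the origin is $\End(E_0)$, where
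$$E_0=k[V]/(x^p\,;\,x\in V^*)$$
is itself a Harish-Chandra module. Completions are now taken over $R'$, and \eqref{eq:adj} remains valid after completion.

\begin{lemma}\label{lem:E}
The completion of $Q(\St\otimes\St^*)$ has a direct summand $E$ with fibre $E_0$ at the origin. The functor $E\otimes_{\hat O'}-$ is an equivalence from $G'$-equivariant $\hat O'$-modules to Harish-Chandra modules over $\hat R'\otimes_{R'}\bar D$.
\end{lemma}

\begin{proof}
The bar complex with terms $k[V]\otimes\bigl((k[V]_{>0})^{\otimes i}\bigr)^{(1)}$ resolves $E_0$. By \S\,\ref{sec:good}, it follows that $E_0\otimes\St$ is good. Both factors are self-dual up to a character, so $E_0^*\otimes\St$ is tilting. Consider the representation of $G'$
$$U'=(E_0^*\otimes\St\otimes\St^*)_{G_1}\simeq\Hom_{G_1}(\St,E_0^*\otimes\St).$$
For a Weyl module $\Delta$, we have $\Ext^1_{G'}(\Delta,U')=\Ext^1_G(\St\otimes\Delta^{(1)},E_0^*\otimes\St)=0$. The same argument applies to the dual, so $U'$ is tilting. The constants are a direct summand of $E_0$, so the trivial representation is a direct summand of $U'$.

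The fibre of $Q(\St\otimes\St^*)$ at the origin is $E_0\otimes U'$. So its algebra $N$ of $D$-linear endomorphisms is a projective $O'$-module with fibre $\End(U')$. The quotients $\m'^jN/\m'^{j+1}N=\End(U')\otimes O'_j$ are good. Hence the maps $(N/\m'^{j+1}N)^{G'}\to(N/\m'^jN)^{G'}$ are surjective, with nilpotent kernels for $j\ge1$. By Lemma~\ref{lem:formal}, the projector onto the trivial summand of $U'$ lifts to an idempotent of $\hat N^{G'}$. Let $E$ be its image.

The map $\hat R'\otimes\bar D\to\End_{\hat O'}(E)$ is an equivariant map of projective modules. It is invertible at the origin, hence everywhere. The last assertion is Morita equivalence, with inverse $\Hom_D(E,-)$.
\end{proof}

\subsubsection{}
Let $T_0\subset T$ be a subtorus and $z\in\bV'$ a point fixed by $T_0$. Write $V=V^{T_0}\oplus V^\perp$. The simple module $E_z$ over the fibre of $D$ at $z$ is the tensor product of a module for $V^{T_0}$ with $k[V^\perp]/(x^p)$. We let $T_0$ act on the second factor. The differential of this action is $\tau$. The largest weight of a cocharacter $\beta$ of $T_0$ on $E_z$ is $(p-1)u(-\beta)$.

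\begin{lemma}\label{lem:weights}
Let $M_D$ be the general fibre of a lift of a module $M$.
\begin{enumerate}[\rm(i)]
\item We have $\Tor_*^{S'}(M_D,k(z))\simeq E_z\otimes M(z)^{(1)}$ for a representation $M(z)$ of $T_0$. Its weights $\nu$ satisfy
$$p\bigl(\nu(\beta)-u(\beta)\bigr)\le h_M(\beta)-u(\beta)$$
for every cocharacter $\beta$ of $T_0$.
\item If $M\neq0$ is Cohen--Macaulay, then $M_D$ is maximal Cohen--Macaulay over $O'$ and its support contains the origin.
\end{enumerate}
\end{lemma}

\begin{proof}
Compute $\Tor$ by the Koszul complex of $z$, whose generators have weights divisible by $p$. The result is a module over $\End(E_z)$ on which the differential of the $T_0$-action is $\tau$. So the multiplicity space of $E_z$ has weights divisible by $p$.

This Koszul complex is filtered, and its associated graded computes
$$\Tor_*^{S'}(M,k)=\Tor_*^S(M,S\otimes_{S'}k).$$
The largest weight of $\beta$ on $S\otimes_{S'}k$ is $(p-1)a(\beta)$. Therefore
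$$p\nu(\beta)+(p-1)u(-\beta)\le h_M(\beta)+(p-1)a(\beta),$$
which is (i). If $M$ is Cohen--Macaulay, the same filtration, with $T_0$ trivial, shows that $M_D$ has projective dimension at most $\dim G$ over $S'$. Its support is then a non-empty union of irreducible components of $\Spec O'$, and these are cones.
\end{proof}

\subsection{The operation $\Phi$}
Let $M$ be admissible. The $\hat O'$-module $\Hom_D(E,\hat M_D)$ is algebraic, being a direct summand of the completion of $\Hom_D(Q(\St\otimes\St^*),M_D)$. It has no higher self-extensions, by Proposition~\ref{prop:lift} and Lemma~\ref{lem:E}. So Lemma~\ref{lem:grad} gives a module $\Phi(M)$ such that
$$\hat M_D\simeq E\otimes_{\hat O'}\widehat{\Phi(M)}.$$
We regard it as a module for $(O,G)$. The operation $\Phi$ is additive on direct summands of $M$, and it is insensitive to shifts of their gradings.

\begin{prop}\label{prop:Phi}
Let $M\ne0$ be admissible.
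\begin{enumerate}[\rm(i)]
\item For $U$ tilting, $O\otimes U$ is a direct summand of $\Phi(O\otimes U^\sharp)$, where $U^\sharp=\St\otimes\St^*\otimes U^{(1)}$ is tilting.
\item $\Phi(M)$ is non-zero and admissible, and $\Phi(M\chi^p)=\Phi(M)\chi$ for every character $\chi$.
\item We have $h_{\Phi(M)}-u\le\frac1p(h_M-u)$.
\item If $M\oplus N$ is admissible and $N\prec M$, then $\Phi(N)\prec\Phi(M)$.
\end{enumerate}
\end{prop}

\begin{proof}
Tensoring with a representation of $G'$ preserves Harish-Chandra modules and lifts. This gives (i), by Lemma~\ref{lem:E}, and the formula in (ii).

A $T$-equivariant section $E_0\to E$ gives a map $E_0\otimes\hat O'\to E$ which is invertible at the origin. Hence $\Tor_*^{S'}(M_D,k)\simeq E_0\otimes\Tor_*^S(\Phi(M),k)^{(1)}$ as representations of $T$. Lemma~\ref{lem:weights} gives (iii), and it shows that $\Phi(M)$ is non-zero and Cohen--Macaulay. The module $\Phi(M\oplus O\otimes U^\sharp)$ has no higher self-extensions, since this can be checked after completion. By (i), $\Phi(M)$ is admissible.

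For (iv), take the complex of Proposition~\ref{prop:lift}\,(iii), pass to the general fibre, complete, and apply $\Hom_D(E,-)$. We get a $\widehat{\Phi(M)}$-resolution of $\widehat{\Phi(N)}$ whose homology in degrees $\le d$ is killed by a power of the ideal of the unstable locus. It is homotopy equivalent to the completion of a $\Phi(M)$-resolution of $\Phi(N)$. A graded module embeds in its completion, so (iv) follows.
\end{proof}

\section{Procesi bundles and Cherednik algebras of quivers}\label{sec:main}

\subsection{Tilting bundles}\label{sec:tilt}

\subsubsection{}
In characteristic $p$, let $\CC$ be the class of direct summands of the modules $\Phi^s(O\otimes U)$, for $s\ge0$ and $U$ tilting. By Proposition~\ref{prop:Phi}\,(i), the class obtained for a given $s$ increases with $s$. Hence:
\begin{equation}\label{eq:C}
\parbox{62ex}{$\CC$ consists of admissible modules, it is stable under finite sums and twists by characters, and it contains $O\otimes U$ for $U$ tilting.}
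\end{equation}
Over $\C$, we fix a prime $p$, and we let $\CC$ consist of the direct summands of the modules $M_\C$, for $M$ in the class just defined over $\overline{\F}_p$. By semicontinuity of $\Tor$, the module $M_\C$ is Cohen--Macaulay and $h_{M_\C}\le h_M$. By Proposition~\ref{prop:lift}, \eqref{eq:C} holds over $\C$ as well.

\begin{theorem}\label{th:tilt}
Let $\delta$ be regular. Up to shifts, only finitely many indecomposable modules of $\CC$ lie in the window of $\delta$. Let $P_\delta$ be their direct sum, and let $H=\End(P_\delta)^\opp$.
\begin{enumerate}[\rm(i)]
\item For every generic $\theta$, the sheaf $(P_\delta)_X$ is a tilting bundle on $X=X_\theta$. It gives an equivalence $D^b(\mathrm{Coh}\,X)\iso D^b(\Mod_{\rm coh}(H))$.
\item The ring $R$ is normal and Gorenstein, and $X\to\Spec R$ is birational. The algebra $H$ has finite global dimension and is maximal Cohen--Macaulay over $R$.
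\end{enumerate}
\end{theorem}

\begin{proof}
Fix $\theta$, and assume first that $k$ has characteristic $p$. Let $n$ be as in Lemma~\ref{lem:start}. For $q=p^s$, choose a character $\chi$ whose coordinates differ by at most $1$ from those of $q\delta$. Put
$$M_j=\Phi^s(O\chi\theta^j),\qquad M=M_0\oplus\dots\oplus M_{n-1}.$$
Proposition~\ref{prop:Phi} shows that $M_j\ne0$ and that
\begin{gather}
M_j\prec M_{j-1}\oplus\dots\oplus M_{j-n},\qquad M_{j+q}=M_j\theta,\label{eq:rel}\\
h_{M_j}-u\le\tfrac1q\,(b-u+\chi+j\theta).\label{eq:bound}
\end{gather}
Evaluate \eqref{eq:bound} at an elementary $\beta$, with $0\le j<n$. The left hand side is an integer. As $s\to\infty$, the right hand side tends to $\delta(\beta)$, which is not an integer. So for $s$ large, $M$ lies in the window of $\delta$.

Over $\C$, we use the modules $(M_j)_\C$ instead. They satisfy \eqref{eq:rel} by Proposition~\ref{prop:lift}, and $M_\C$ lies in the window. The rest of the proof applies to both cases.

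By Proposition~\ref{prop:window}, the vector bundle $M_X$ has no higher self-extensions and $\End(M_X)=\End(M)$. In particular $(M_0)_X\neq0$, and it has positive rank everywhere because $X$ is connected. By \eqref{eq:thick} and \eqref{eq:rel}, the thick subcategory generated by $M_X$ contains $(M_j)_X$ for all $j\ge0$. So it contains $(M_0)_X\otimes L^j$ for all $j\ge0$. The bundles $L^j$, $j\ge0$, generate the derived category of quasi-coherent sheaves \cite[Theorem 4]{Or}. If $\RHom(M_X,\mathscr F)=0$, we deduce that $(M_0)_X^*\otimes\mathscr F=0$, hence $\mathscr F=0$. Thus $M_X$ is a tilting bundle. As usual, it gives a derived equivalence, and $\End(M)$ has finite global dimension because $X$ is smooth.

Let $N\in\CC$ lie in the window. Then $M_X\oplus N_X$ has no higher self-extensions. So $N_X$ corresponds to a module over $\End(M)$ of finite projective dimension with no higher extensions into the free module. Such a module is projective. By Proposition~\ref{prop:window}, $N\in\add M$. This proves the finiteness assertion and shows that $\add P_\delta=\add M$. We obtain (i).

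By \eqref{eq:RO}, $R$ is a normal domain. The generic fibre of $X\to\Spec R$ has trivial dualizing sheaf, and its structure sheaf has no higher cohomology. So it is a point, and the map is birational. Since the canonical bundle of $X$ is trivial, Grothendieck duality shows that $R$ is Gorenstein and that $\RHom_R(H,R)\simeq H$. This gives (ii).
\end{proof}

\begin{corollary}\label{cor:main}
Let $X$ be a quiver variety over $k$ with generic $\theta$, for an arbitrary quiver and arbitrary $v$ and $w$. Then $X$ has a tilting bundle having $\CO_X$ as a direct summand.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:refl}, we may assume that $(v,w)$ is dominant. Let $\kappa\in\Z^I$ be the character $\det V$, so that $u-\kappa/2=a/2$. By Lemma~\ref{lem:flat}, $O$ lies in the window of every $\delta$ close to $-\kappa/2$. Take such a $\delta$ which is regular.
\end{proof}

\subsection{Microlocalization}\label{sec:loc}

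\subsubsection{}
Let $k=\C$. Fix a regular $\delta$, write $P=P_\delta$, and let $\lambda\in\C^I$. The quantization $P_\lambda$ of $P$ is given by Proposition~\ref{prop:lift}. We define
$$H_\lambda=\End(P_\lambda)^\opp.$$
It is a filtered algebra with associated graded $H$. So it is noetherian and has finite global dimension. It does not depend on $\theta$. If $O$ lies in the window, its projector is an idempotent $e$ with
$$eH_\lambda e=A_\lambda:=\bigl(D/D(\tau+\lambda)(\g)\bigr)^G.$$

Let $\HC_\lambda$ be the category of finitely generated Harish-Chandra modules. An object $N$ has a good $G$-stable filtration, and $\gr N$ is a module. Let $\HC_\lambda^{\theta\text{-us}}$ be the Serre subcategory defined by $(\gr N)_{X_\theta}=0$. The quotient $\HC_\lambda/\HC_\lambda^{\theta\text{-us}}$ is the category of microlocal modules on $X_\theta$. It is the algebraic form of the category of good modules with F-action over the reduced W-algebra of \cite{KR}; see \cite{MN1} and \cite[\S\,5.5]{BPW}.

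\begin{theorem}\label{th:loc}
Let $\theta$ be generic, and assume that
\begin{equation}\label{eq:dom}
\parbox{62ex}{$(\lambda-\delta)\cdot\gamma$ and $\theta\cdot\gamma$ have the same sign, for all $0<\gamma\le v$ such that $\lambda\cdot\gamma\in\Z$.}
\end{equation}
Then $\Hom(P_\lambda,-)$ induces an equivalence of abelian categories
$$\HC_\lambda/\HC_\lambda^{\theta\text{\rm-us}}\iso\Mod_{\rm coh}(H_\lambda).$$
For every $\lambda$, there is a generic $\theta$ satisfying \eqref{eq:dom}.
\end{theorem}

As in \cite[\S\,2.6]{KR}, we compare $P_\lambda$ with its twists by negative powers of an ample bundle. The comparison is made in positive characteristic.

\subsubsection{}
For the next lemma, $k$ has characteristic $p$ and $\lambda\in\F_p^I$. Let $M_\lambda$ be the general fibre of a lift of a Cohen--Macaulay module $M$. Consider the interval
$$J_M(\beta)=\bigl[\,u(-\beta)-h_M(-\beta),\ h_M(\beta)-u(\beta)\,\bigr]\cap\Z.$$

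\begin{lemma}\label{lem:modp}
Assume that $\lambda(\beta)$ is not the residue of an element of $J_M(\beta)$, for any elementary $\beta$ with $\theta(\beta)<0$. Then the $D$-linear endomorphisms of $M_\lambda$ descend to an Azumaya algebra $\SB$ on $X'$, and $\Ext^i(M_\lambda,M_\lambda)\iso H^i(X',\SB)$ for all $i$.
\end{lemma}

\begin{proof}
Twisting by a character with differential $-\lambda$, we may assume that $\lambda=0$. The intervals then contain no multiple of $p$. Let $\SH=\RHom_{\bar D}(M_D,M_D)$, computed from a resolution by objects $Q(U)$ with $U$ projective over $G_1$. It is a complex of $G'$-equivariant $O'$-modules. By \eqref{eq:adj}, its $G'$-cohomology is $\Ext^*(M_D,M_D)$. By Lemma~\ref{lem:weights}\,(ii), $M_D$ is locally free on the semistable locus, where $\SH$ descends to $\SB$. It remains to check the hypothesis of Lemma~\ref{lem:A} on $\bV'$.

Consider a stratum, with the notation of \S\,\ref{sec:HN}. The point $z$ is fixed by the torus $T_0$ generated by the $\beta_r$. Let $\nu,\nu'$ be weights of $M(z)$. Lemma~\ref{lem:weights}, applied to $\beta_r$ and $-\beta_r$, gives
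\begin{align*}
p\bigl(\nu(\beta_r)-u(\beta_r)\bigr)&\le h_M(\beta_r)-u(\beta_r),\\
p\bigl(\nu'(\beta_r)+u(-\beta_r)\bigr)&\ge u(-\beta_r)-h_M(-\beta_r).
\end{align*}
If the first left hand side were at least the second one, it would be a multiple of $p$ in $J_M(\beta_r)$. Hence $\nu(\beta_r)-\nu'(\beta_r)<a(\beta_r)$. Summing over $r$ gives $\nu(\beta)-\nu'(\beta)<a(\beta)$.

Divide all weights by $p$, so that they become the weights for $G'$. The weights of $E_z$ span an interval of length $c=\frac{p-1}pa(\beta)$. By Lemma~\ref{lem:B}, the restriction of $\RHom_{O'}(M_D,M_D)$ to the stratum has weights $<a(\beta)+c-b(\beta)$. Since $\bar D$ is Azumaya, this complex is $\bar D\otimes_{O'}\SH$. The monomials with exponents $<p$ form a basis of $\bar D$ over $O'$, and one of them has weight $c$. So the restriction of $\SH$ has weights $<a(\beta)-b(\beta)$.
\end{proof}

\subsubsection{}
We return to $k=\C$.

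\begin{prop}\label{prop:shift}
Assume \eqref{eq:dom}. Then $\add P_\lambda=\add(P\theta^{-j})_\lambda$ for all $j\ge0$.
\end{prop}

\begin{proof}
The module $M=P\oplus P\theta^{-j}$ is admissible by \eqref{eq:C}. Let $B=\End(M_\lambda)$ and let $f\in B$ be the projector onto either summand. We must show that $BfB=B$.

Let $\beta$ be elementary with $\theta(\beta)<0$. Then $h_M(-\beta)=h_P(-\beta)<u(-\beta)-\delta(\beta)$. So every $m\in J_M(\beta)$ is greater than $\delta(\beta)$. By \eqref{eq:dom}, $\lambda(\beta)\ne m$.

We now spread out. Choose a minimal equivariant free resolution of $M$ over $S$, and the terms $\tilde Q(U_i)$, $i\le d+2$, of a resolution of $\tilde M$. These involve finitely many representations of $G$. Choose a finitely generated subring $\Lambda\subset\C$, smooth over $\Z$, over which these data and $\lambda$ are defined, and in which the finitely many numbers $\lambda(\beta)-m$ are invertible. After localizing $\Lambda$, we may assume the following for every algebraically closed field $k$ over $\Lambda$.
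\begin{itemize}
\item Both complexes stay exact over $k$, and the representations in them become tilting. So $M_k$ is good and Cohen--Macaulay, $h_{M_k}\le h_M$, and $\tilde M_k$ is a lift of $M_k$.
\item The module $P_k$ gives a tilting bundle on $X_k$. So $\End(P_k)$ has finite global dimension, by Proposition~\ref{prop:window}.
\end{itemize}
As all the $M_k$ are good, the complex $\Hom_G(U_\bullet,\tilde M_\Lambda)$ commutes with base change. Modulo $\hbar$, it is a complex of finite modules over the finitely generated algebra $R_\Lambda$ \cite{Se}, and over $\C$ it is exact in degrees $1,\dots,d+1$. By generic freeness, we may assume that it is exact in these degrees over $\Lambda$ and over every $k$. It follows that
$$\Ext^i(M_{k,\lambda},M_{k,\lambda})=0\quad(0<i\le d),\qquad\End(M_{k,\lambda})=B_k:=B_\Lambda\otimes k,$$
and $\gr B_k=\End(M_k)$. In particular, $fB_kf$ has finite global dimension. The associated graded of $B_\Lambda/B_\Lambda fB_\Lambda$ is finite over $R_\Lambda$, so we may also assume that this quotient is free over $\Lambda$. It is then enough to show that $B_kfB_k=B_k$ for one $k$.

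There is a homomorphism $\Lambda\to\F_p$ for some $p$: map $\Lambda$ to a number field and take a large split prime. Let $k=\overline{\F}_p$. By Lemma~\ref{lem:modp}, $R\Gamma(X',\SB)=B_k$. We apply \cite[Proposition 2.2]{BK} to the Azumaya algebra $f\SB f$. That result concerns a smooth connected variety with trivial canonical bundle which is proper over an affine variety. It says that $R\Gamma$ is a derived equivalence for any Azumaya algebra on it which has no higher cohomology and whose global sections have finite global dimension.

The $f\SB f$-module $f\SB$ contains $f\SB f$ as a direct summand. It has no higher self-extensions, and its endomorphisms are given by $B_k$. So $fB_k$ has no higher extensions into $fB_kf$, and it is therefore projective. Thus $f\SB\in\add(f\SB f)$, which means that $B_kfB_k=B_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:loc}]
Let $N\in\HC_\lambda$. For $j\gg0$, Proposition~\ref{prop:window} applies to $P\theta^{-j}$ and $\gr N$. It gives
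$$\Ext^i(P\theta^{-j},\gr N)=H^i\bigl(X,\,P_X^*\otimes L^j\otimes(\gr N)_X\bigr).$$
For $j\gg0$, this vanishes when $i>0$, and it vanishes for $i=0$ if and only if $(\gr N)_X=0$. The resolution of Proposition~\ref{prop:lift} gives a filtered complex computing $\Ext^*((P\theta^{-j})_\lambda,N)$, whose associated graded computes the groups above. By Proposition~\ref{prop:shift}, we conclude that $\Ext^{>0}(P_\lambda,N)=0$, and that $\Hom(P_\lambda,N)=0$ if and only if $N\in\HC_\lambda^{\theta\text{-us}}$.

The $H_\lambda$-module $\Hom(P_\lambda,N)$ is finitely generated, since its associated graded embeds in $\Hom(P,\gr N)$. Thus $\Hom(P_\lambda,-)$ is an exact functor to $\Mod_{\rm coh}(H_\lambda)$, and its left adjoint $P_\lambda\otimes_{H_\lambda}-$ is fully faithful. It therefore identifies its target with the quotient by its kernel.

Finally, $(\lambda-\delta)\cdot\gamma\neq0$ whenever $\lambda\cdot\gamma\in\Z$, because $\delta$ is regular. So \eqref{eq:dom} holds for any generic $\theta$ whose direction is close to that of $\mathrm{Re}\,\lambda-\delta$. If this vector is zero, the condition is empty.
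\end{proof}

\subsection{The Hilbert scheme}\label{sec:hilb}
Take one vertex with one loop, $v=n$, $w=1$ and $\theta=1$. Then $V=\g\times k^n$ and $X=\Hilb^n\mathbb A^2$. For $\lambda=c$, the module $Q(\C)$ is the module $\mathscr L_c$ of \cite{KR}.

If $\beta$ has $m$ coordinates equal to $1$ and the others equal to $0$, then
$$u(\beta)=m(n-m)+m,\qquad u(-\beta)=b(\pm\beta)=m(n-m).$$
So $O$ lies in the window exactly when $-1<\delta<0$. Take $-1/n<\delta<0$. Theorem~\ref{th:tilt} gives a tilting bundle on the Hilbert scheme containing the structure sheaf, in every characteristic. This includes the primes $p\le n$, for which $k[\mathbb A^{2n}]\rtimes S_n$ has infinite global dimension.

Over $\C$, Condition \eqref{eq:dom} becomes
$$c\notin\tfrac1m\Z_{<0}\quad\text{for }1\le m\le n.$$
For $c\notin\frac1{n!}\Z_{<0}$, Theorem~\ref{th:loc} and \cite[\S\,4.3]{KR} show that $H_\lambda$ is Morita equivalent to the rational Cherednik algebra with parameter $c$.

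\begin{thebibliography}{TvdK}

\bibitem[BFG]{BFG} R.~Bezrukavnikov, M.~Finkelberg and V.~Ginzburg, \emph{Cherednik algebras and Hilbert schemes in characteristic $p$}, Represent. Theory \textbf{10} (2006), 254--298.

\bibitem[BK]{BK} R.~Bezrukavnikov and D.~Kaledin, \emph{McKay equivalence for symplectic resolutions of quotient singularities}, Proc. Steklov Inst. Math. \textbf{246} (2004), 13--33.

\bibitem[BL]{BL} R.~Bezrukavnikov and I.~Losev, \emph{Etingof's conjecture for quantized quiver varieties}, Invent. Math. \textbf{223} (2021), 1097--1226.

\bibitem[BM]{BM} R.~Bezrukavnikov and I.~Mirkovi\'c, \emph{Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution}, Ann. of Math. \textbf{178} (2013), 835--919.

\bibitem[BMR]{BMR} R.~Bezrukavnikov, I.~Mirkovi\'c and D.~Rumynin, \emph{Localization of modules for a semisimple Lie algebra in prime characteristic}, Ann. of Math. \textbf{167} (2008), 945--991.

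\bibitem[BPW]{BPW} T.~Braden, N.~Proudfoot and B.~Webster, \emph{Quantizations of conical symplectic resolutions I: local and global structure}, Ast\'erisque \textbf{384} (2016), 1--73.

\bibitem[CB]{CB} W.~Crawley-Boevey, \emph{Geometry of the moment map for representations of quivers}, Compositio Math. \textbf{126} (2001), 257--293.

\bibitem[Do]{Do} S.~Donkin, \emph{Polynomial invariants of representations of quivers}, Comment. Math. Helv. \textbf{69} (1994), 137--141.

\bibitem[Ei]{Ei} D.~Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. \textbf{260} (1980), 35--64.

\bibitem[GL]{GL} I.~Gordon and I.~Losev, \emph{On category $\mathcal O$ for cyclotomic rational Cherednik algebras}, J. Eur. Math. Soc. \textbf{16} (2014), 1017--1079.

\bibitem[Gr]{Gr} F.~Grosshans, \emph{Algebraic homogeneous spaces and invariant theory}, Lecture Notes in Math. \textbf{1673}, Springer, 1997.

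\bibitem[Ha]{Ha} M.~Haiman, \emph{Vanishing theorems and character formulas for the Hilbert scheme of points in the plane}, Invent. Math. \textbf{149} (2002), 371--407.

\bibitem[HLS]{HLS} D.~Halpern-Leistner and S.~Sam, \emph{Combinatorial constructions of derived equivalences}, J. Amer. Math. Soc. \textbf{33} (2020), 735--773.

\bibitem[Ja]{Ja} J.~C.~Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem[Ka]{Ka} D.~Kaledin, \emph{Derived equivalences by quantization}, Geom. Funct. Anal. \textbf{17} (2008), 1968--2004.

\bibitem[KR]{KR} M.~Kashiwara and R.~Rouquier, \emph{Microlocalization of rational Cherednik algebras}, Duke Math. J. \textbf{144} (2008), 525--573.

\bibitem[Ki]{Ki} A.~King, \emph{Moduli of representations of finite dimensional algebras}, Quart. J. Math. \textbf{45} (1994), 515--530.

\bibitem[Lo]{Lo} I.~Losev, \emph{Localization theorems for quantized symplectic resolutions}, arXiv:2103.11193.

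\bibitem[Ma]{Ma} A.~Maffei, \emph{A remark on quiver varieties and Weyl groups}, Ann. Sc. Norm. Super. Pisa (5) \textbf{1} (2002), 649--686.

\bibitem[MN1]{MN1} K.~McGerty and T.~Nevins, \emph{Derived equivalence for quantum symplectic resolutions}, Selecta Math. \textbf{20} (2014), 675--717.

\bibitem[MN2]{MN2} K.~McGerty and T.~Nevins, \emph{Compatibility of $t$-structures for quantum symplectic resolutions}, Duke Math. J. \textbf{165} (2016), 2529--2585.

\bibitem[Or]{Or} D.~Orlov, \emph{Remarks on generators and dimensions of triangulated categories}, Mosc. Math. J. \textbf{9} (2009), no.~1.

\bibitem[RSV]{RSV} T.~Raedschelders, \v S.~\v Spenko and M.~Van den Bergh, \emph{The Frobenius morphism in invariant theory}, Adv. Math. \textbf{348} (2019), 183--254.

\bibitem[Re]{Re} M.~Reineke, \emph{The Harder--Narasimhan system in quantum groups and cohomology of quiver moduli}, Invent. Math. \textbf{152} (2003), 349--368.

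\bibitem[Se]{Se} C.~S.~Seshadri, \emph{Geometric reductivity over arbitrary base}, Adv. Math. \textbf{26} (1977), 225--274.

\bibitem[SV]{SV} \v S.~\v Spenko and M.~Van den Bergh, \emph{Non-commutative resolutions of quotient singularities for reductive groups}, Invent. Math. \textbf{210} (2017), 3--67.

\bibitem[Te]{Te} C.~Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. \textbf{152} (2000), 1--43.

\bibitem[TvdK]{TvdK} A.~Touz\'e and W.~van der Kallen, \emph{Bifunctor cohomology and cohomological finite generation for reductive groups}, Duke Math. J. \textbf{151} (2010), 251--278.

\bibitem[We]{We} B.~Webster, \emph{Coherent sheaves and quantum Coulomb branches I: tilting bundles from integrable systems}, arXiv:1905.04623.

\end{thebibliography}

\end{document}
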